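\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ep}{\varepsilon}
\newcommand{\h}{\mathfrak h}
\newcommand{\Zv}{Z^{\mathrm{ver}}}

\title{Closing the holes: open $r$-spin theory\\ with $r/2$ boundary states in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tessler and Zhao used point insertion to define genus-zero open $r$-spin theories with several boundary states. The largest has $\lfloor r/2\rfloor$ states, the number predicted by Hori. For even $r$ we construct this theory in every genus, together with its Fermat analogues in an odd number of variables, and we compute it.
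\begin{enumerate}
\item The Fourier transform of the open partition function is an explicit shift of the closed one. In the $r$-spin case it is a Wronskian of $r/2$ Gelfand--Dikii wave functions. This is an all-genus open analogue of Witten's conjecture with $r/2$ boundary states.
\item The proof rests on a Stokes identity that trades a boundary circle for an internal marking. It extends Kontsevich's ribbon graph identity to all even $r$, and uses no Strebel differentials.
\end{enumerate}
\end{abstract}

\section{Introduction}
By the Witten--Kontsevich theorem \cite{W1,K}, the integrals of $\psi$-classes over $\Mbar_{p,n}$ generate a tau function of the KdV hierarchy. Witten \cite{W2} then considered curves with an $r$-th root $S$ of $\omega_C(-\sum a_iz_i)$. Their moduli space carries a class $c_W$, which is the Euler class of $(R^1\pi_*S)^\vee$ when $S$ has no sections. For an integer $m\ge1$ set
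\[
Z^c(t)=\exp\sum_{p,n}\frac{\ep^{2p-2}}{n!}\sum_{\substack{0\le a_i\le r-2\\ d_i\ge0}}\Big(\int_{\Mbar^{1/r}_{p,(a_1,\dots,a_n)}}c_W^m\,\psi_1^{d_1}\cdots\psi_n^{d_n}\Big)\,t^{a_1}_{d_1}\cdots t^{a_n}_{d_n},
\]
where a generic $r$-spin curve has $r$ automorphisms. For $m=1$, Witten conjectured that $Z^c$ is a tau function of the $r$-th Gelfand--Dikii hierarchy, and Faber, Shadrin and Zvonkine proved it \cite{FSZ}. For general $m$ it is the narrow FJRW partition function of $(x_1^r+\dots+x_m^r,\mathbb Z/r\mathbb Z)$.

Intersection theory for surfaces with boundary began with Pandharipande, Solomon and Tessler \cite{PST}. Their theory, which corresponds to $r=2$, exists in all genera and is governed by the KdV wave function \cite{Bur,Tes,BT}. Buryak, Clader and Tessler \cite{BCT1,BCT2} defined an open $r$-spin theory of disks with one boundary state. They related it to the Gelfand--Dikii wave function and conjectured that the relation persists in higher genus \cite{BCT3}.

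Hori predicted a theory with $\lfloor r/2\rfloor$ boundary states (see \cite{TZ2}). Tessler and Zhao \cite{TZ1,TZ2} built genus-zero theories with $\h+1$ states for each $0\le\h<\lfloor r/2\rfloor$. Their method, \emph{point insertion}, cancels a boundary node against a moduli space in which one half-node has become an internal marking. In \cite{TZ3} they treated genus one for $\h=0$. They found there that the positivity boundary conditions used for disks break down. They also noted that no link to an integrable hierarchy was known, or even conjectured, for the theories with more states.

In this paper we construct and solve the maximal theory, $\h=r/2-1$, in all genera. Throughout, $r=2N$ is even and $m$ is odd.

\subsection{Main results}
The genus $g$ of a surface with boundary is the genus of its double. In Section \ref{sec:corr} we glue moduli spaces of graded $r$-spin surfaces into compact spaces without boundary, and construct a real Witten class on them. Integrating its $m$-th power against $\psi$-classes gives numbers
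\[
\langle\tau^{a_1}_{d_1}\cdots\tau^{a_l}_{d_l}\sigma^{b_1}\cdots\sigma^{b_k}\rangle^o_g,\qquad 0\le a_i\le r-2,\quad b_j\in\{0,2,\dots,r-2\}.
\]

\begin{thm}\label{thm:exist}
These numbers are rational and independent of all choices, for every $g\ge0$.
\end{thm}

Let $s_j$, $0\le j<N$, be the variable of the boundary twist $r-2-2j$, and put
\[
Z^o(s,t)=\exp\sum_{g\ge0}\ep^{g-1}\Big\langle\exp\Big(\sum t^a_d\tau^a_d+\sum s_j\sigma^{r-2-2j}\Big)\Big\rangle^o_g .
\]
For a parameter $c\neq0$ define
\[
f_d(c)=-\frac{(2d-1)!!}{2^{d+1}c^{2d+1}},\qquad
\xi=-\frac23\delta_{r,2}c^3+\sum_{d\ge0}\frac{2^dc^{2d+1}}{(2d+1)!!}\,t^{N-1}_d,
\]
\[
\hat t^a_d=\sum_{k\ge0}\frac{c^{2k}}{k!}t^a_{d+k}-\delta_{a,0}\delta_{d,0}c^2,\qquad
\Psi(t,c)=c^{-N/2}e^{\xi/\ep}\,\frac{Z^c\big(t^a_d+\delta_{a,N-1}\,r\ep f_d(c)\big)}{Z^c(t)} .
\]
We write $\int_c$ for the stationary phase expansion at $s=(0,\dots,0,c)$, normalized in Section \ref{sec:fourier}.

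\begin{thm}\label{thm:main}
We have
\begin{equation}\label{eq:main}
\int_c Z^o(s,\hat t)\,ds_0\cdots ds_{N-1}=\Psi(t,c).
\end{equation}
The left-hand side is an invertible Fourier transform, so \eqref{eq:main} determines every open correlator in every genus.
\end{thm}

\begin{cor}\label{cor:wr}
Let $m=1$, and let $\Phi(z)$ be the Baker--Akhiezer wave function of the tau function $Z^c$. Up to a factor depending only on $c$ and $\ep$, the integral \eqref{eq:main} is the Wronskian of $\Phi(z_1),\dots,\Phi(z_N)$, where $z_1,\dots,z_N$ are the roots of $z^N=-\sqrt{-1}\,c$.
\end{cor}

In genus zero our moduli spaces, bundles and point insertions are those of \cite{TZ2}. Two conventions differ. First, we fix the orientation by another recipe, and have not compared its signs with those of \cite{TZ1}. Second, we cancel contracted boundaries in pairs, where \cite{TZ2} imposes positivity. Proposition \ref{prop:compare} shows that positivity changes nothing for $m\ge3$, and multiplies \eqref{eq:main} by an explicit factor for $m=1$.

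\subsection{The hole-closing technique}
The Feynman diagrams of \eqref{eq:main} are graded surfaces joined by bands, so each diagram is itself a surface with boundary. We call its boundary circles \emph{holes}. The weighted sum of all diagrams turns out to be a cycle. Applying Stokes' theorem to the angular form of a hole then replaces that hole by an internal marking of twist $N-1$. Closing every hole gives Theorem \ref{thm:close}, which for $r=2$ contains Kontsevich's main identity \cite{K}.

Several ideas here have earlier sources. The shrinking of holes is the physical picture of open--closed duality in \cite{GR,HHKS}. The Laplace transform for $r=2$ is discussed in \cite{DW}. Viewing ribbon graphs as nodal surfaces with boundary is due to Costello \cite{Cos}, and Barannikov \cite{Bar} related graph cocycles with Kontsevich's propagators to $\psi$-classes. In genus zero, Gross, Kelly and Tessler \cite{GKT} obtained invariants from oscillatory integrals of choice-dependent disk counts. Our condition (C2) below is the forgetful condition of \cite{PST,BCT2}.

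\subsection{Structure of the paper}
Section \ref{sec:review} reviews graded surfaces and orients their moduli. Section \ref{sec:corr} defines the correlators. Section \ref{sec:close} proves the hole-closing theorem, and Section \ref{sec:fourier} deduces the main results. Section \ref{sec:compare} contains the comparison with \cite{TZ2}, a numerical check and the limits of the method.

\section{Review of graded $r$-spin surfaces, and orientations}\label{sec:review}
\subsection{The moduli spaces}
Let $\Sigma$ be a compact Riemann surface with boundary, with internal markings $z_i$, boundary markings $x_j$ and double $C$. A \emph{graded $r$-spin structure} is a line bundle $S$ on $C$ with a real structure and a real isomorphism
\[
S^{r}\cong\omega_C\big(-\textstyle\sum a_i(z_i+\bar z_i)-\sum b_jx_j\big),
\]
together with a \emph{grading}, which is an orientation of the real part of $S$ over $\partial\Sigma\setminus\{x_j\}$. We require $r$-th powers of real vectors to be non-negative along $\partial\Sigma$. A boundary marking is \emph{legal} if the grading jumps there, and \emph{illegal} otherwise. We always work on the coarse curve, and write $J=S^\vee\otimes\omega_C$. The \emph{Witten bundle} $\mathcal W$ has fibre $H^0(J)_\R$ wherever $H^0(S)=0$.

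A \emph{type} $v$ records the genus and the twists and legality of the markings. Twists range as in the introduction. We write $\Mbar_v$ for the moduli space of stable graded surfaces of type $v$. We also allow closed types, for which $C=\Sigma\sqcup\overline\Sigma$. For open types we use the following facts from \cite[Section 2]{TZ1}.
\begin{itemize}
\item $\Mbar_v$ is a compact orbifold with corners of dimension $3g-3+k+2l$. A generic point of a face has either one boundary node or one \emph{contracted boundary}. The latter is an unmarked circle shrunk to a point, which retains its grading.
\item A node is \emph{Neveu--Schwarz} (NS) if its two twists lie in $\{0,\dots,r-2\}$. They then add up to $r-2$, and normalizing the node does not change $H^*(S)$. Since $r$ is even, every boundary node is NS, with even twists and exactly one legal half-node.
\item The number of legal markings is congruent to $e+g-1$ modulo $2$, where
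\[
e=h^1(S)-h^0(S)=\tfrac1r\big(2\textstyle\sum a_i+\sum b_j+(g-1)(r-2)\big).
\]
\end{itemize}
When an NS node of the underlying surface is smoothed, the two $r$-th roots can be identified over the neck in $r$ ways. At an internal node all $r$ are allowed. At a boundary node exactly one matches the gradings. So a boundary node face is the moduli space of its normalizations, counted once.

\begin{obs}\label{obs}
(a) A disk with $2\sum a_i+\sum b_j\le2r-4$ has $e=0$, because $e$ is an integer. It therefore has an odd number of legal markings.

(b) If every irreducible component of $\Sigma$ meets $\partial\Sigma$, then $H^0(S)=0$. Indeed, for a real section $\eta$, the differential $\eta^r$ has non-negative period on each boundary circle, contracted or not. These periods add up to zero by Stokes' theorem, so $\eta$ vanishes along $\partial\Sigma$.
\end{obs}

\subsection{Relative orientations}
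Let $\mathfrak o_v$ be the orientation system of the determinant line of the real operator $\bar\partial_J$. A \emph{relative orientation} identifies $\mathfrak o_v$ with the orientation system of $\Mbar_v$. For closed types we use the complex one, and for disconnected surfaces the product.

\begin{prop}\label{prop:or}
The types with at most one illegal marking have relative orientations $o_v$ with the following properties, where $v$ has only legal markings.
\begin{enumerate}
\item[(a)] On a boundary node face, $o_v$ induces the orientation of the normalization.
\item[(b)] Along an internal NS node, $o_v$ is the orientation of the normalization times the complex orientation of the normal direction.
\item[(c)] For a disk with $e=\dim\Mbar_v=0$, every point of $\Mbar_v$ is positive.
\item[(d)] Reversing the grading on an unmarked boundary circle reverses $o_v$.
\item[(e)] Adding an illegal marking of twist $0$ multiplies $o_v$ by the orientation of $\partial\Sigma$.
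\end{enumerate}
\end{prop}

\begin{proof}
We use a standard construction \cite[Chapter 8]{FOOO}, \cite[Section 2]{Sol}. Given real line bundles $E,E'$ on $C$, an isomorphism of their real parts over $\partial\Sigma$ orients $\det\bar\partial_E\otimes(\det\bar\partial_{E'})^\vee$. One pinches off a disk at each boundary circle, identifies $E$ with $E'$ over these disks, and takes complex orientations on the remaining closed curve. The result is compatible with linear gluing. It changes sign if the isomorphism is multiplied by $-1$ on a circle where the real parts are orientable.

Apply this to $J$ and
\[
K=T_C\Big(-\sum_{x\text{ legal}}x-\sum_{y\text{ illegal}}2y-\sum_i(z_i+\bar z_i)\Big).
\]
The orientation of $\partial\Sigma$ orients the real part of $K$ away from the markings, and jumps exactly at the legal ones. The grading does the same for $J$, so it gives the required isomorphism. If all markings are legal, $H^1(K)_\R$ is the tangent space of $\Mbar_v$, and we obtain $o_v$. If there is an illegal marking $y$, it is the tangent space of the $\R_+$-bundle of positive tangent vectors at $y$. When $y$ is plumbed to another boundary point, this vector serves as the gluing parameter. We orient $\R_+$ towards the nodal surface, and place it first, to define $o_v$.

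For (a), regard the half-nodes as strip-like ends. On each end both operators have the form $\bar\partial+\mu$ with boundary condition $\R$, for a non-resonant constant $\mu$. Sections of $K$ may be bounded at the legal end and must decay at the illegal one. These conditions are dual, so $K$ glues to the bundle $K$ of the smoothed surface, and likewise for $J$. The boundary isomorphism extends over the ends so that the two constants $\mu$ lie in the same non-resonant interval. The comparison of $J$ with $K$ therefore commutes with gluing. Linear gluing for $K$ is the differential of the plumbing map, which proves (a).

At an internal node the determinant lines change only by complex factors, which gives (b). In (c) both $J$ and $K$ have degree $-1$, so they are isomorphic compatibly with the boundary isomorphism. Part (d) was noted above. Finally, an extra internal marking of twist $0$ changes $K$ by a complex line, so it multiplies $o_v$ by the orientation of $\Sigma$. Letting this marking reach $\partial\Sigma$ and using (a) and (c) gives (e).
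\end{proof}

\section{Witten forms and correlators}\label{sec:corr}
\subsection{The real Witten form}
We use a real version of Witten's topological construction of $c_W$ \cite{W2,Moc}.

An \emph{obstruction datum} on $\Mbar_v$ is a representable \'etale map $U\to\Mbar_v$ with finite fibres, and a smooth compactly supported family $(\iota_u)_{u\in U}$ of conjugation-invariant $S$-valued $(0,1)$-forms. The supports must avoid $\partial\Sigma$ and the special points. The forms $\iota_1,\dots,\iota_n$ over each moduli point must span $H^1(S)_\R$. Locally on $\Mbar_v$, put
\[
B=\R^n,\qquad A=\Big\{(\eta,b):\ \eta\text{ a real section of }S,\ \bar\partial\eta=\sum b_k\iota_k\Big\},\qquad
\theta_k(\eta)=\sqrt{-1}\int_C\eta^{r-1}\iota_k\in\R .
\]
Then $A$ is a vector bundle of rank $n-e$. The projection $A\to B$ computes $H^*(S)_\R$, and by Serre duality its transpose computes $H^*(J)_\R$.

The map $\phi:A\to B$, $\phi(\eta,b)=b+\theta(\eta)$, is proper. Indeed, $\sum b_k\theta_k$ is a multiple of $\int_Cd(\eta^r)=0$, so $|\phi|^2=|b|^2+|\theta|^2$. Both terms are homogeneous. If both vanish, then $\eta^{r-1}\in H^0(J)$ annihilates $H^1(S)$, and so $\eta=0$.

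Fix an even bump function $\rho$ on $\R$ of integral $1$, and define the \emph{Witten form} by fibre integration:
\[
\Theta_v=\int_{A/\Mbar_v}\phi^*\prod_{k=1}^n\rho(b_k)\,db_k .
\]
A sheet of $U$ on which $\iota$ vanishes adds an identity summand to $\phi$ and does not change the integral. Hence $\Theta_v$ is a global closed $e$-form with values in $\mathfrak o_v$. It commutes with pullback and is multiplicative under disjoint union. We need three further properties.
\begin{itemize}
\item Since $\phi$ is odd, $\Theta_v=0$ when $e$ is odd. Thus no signs arise from reordering Witten forms.
\item If $H^0(S)=0$, we may scale $\theta$ to zero, so $\Theta_v$ is an Euler form of $\mathcal W$. It equals $1$ if also $e=0$.
\item For a closed type, $\Theta_v$ represents $c_W$. This is the topological definition of \cite{W2,Moc}; see \cite{CLL} for its agreement with the algebraic ones.
\end{itemize}

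\subsection{Coherent data}
By \emph{data} on $\Mbar_v$ we mean an obstruction datum and a Hermitian connection on each cotangent line $\LL_i$.

\begin{lem}\label{lem:coh}
Data can be chosen for all types, invariantly under relabelling, so that:
\begin{enumerate}
\item[(C1)] along an NS node they are induced from the data of the normalization;
\item[(C2)] they are pulled back under forgetting an illegal marking of twist $0$, whenever the result is stable;
\item[(C3)] at a contracted boundary they do not depend on its grading.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bar v$ be obtained from $v$ by removing all illegal markings of twist $0$. If $\bar v$ is unstable, then by Observation \ref{obs}(a) it is an unmarked annulus, or a disk with at most two boundary markings and no internal one. In both cases $H^*(S)=0$ by Observation \ref{obs}, and we take $U=\emptyset$. If $\bar v\ne v$ is stable, we pull back the data of $\bar v$. This preserves (C3). It also preserves (C1), since a piece cut off by an NS node that becomes unstable is a disk with empty data.

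For $v=\bar v$ we use induction on the dimension. Condition (C1) prescribes the data on the NS strata, and by induction the prescriptions agree on overlaps. We extend first over the strata with contracted boundaries, starting from the deepest and forgetting the gradings of those boundaries. We then extend over all of $\Mbar_v$.

Each step extends from a closed union $W$ of strata. Pull back $U$ to a neighbourhood that retracts onto $W$, and extend $\iota$ smoothly with compact support. Spanning $H^1(S)_\R$ is an open condition, so it holds everywhere after we add finitely many charts disjoint from $W$. Metrics and connections extend by a partition of unity.
\end{proof}

Fix such data, and let $\psi_i$ also denote the Chern form of $\LL_i$. Suppose that the internal markings of a possibly disconnected graded surface carry exponents $d_i$. On its moduli space we write
\[
\Omega=\prod_{\text{components }v}\Theta_v^m\ \prod_i\psi_i^{d_i}.
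\]
As $m$ is odd, the relative orientations allow us to integrate $\Omega$.

\subsection{Point insertion and correlators}
An \emph{elementary disk} is a disk with one internal marking, of twist $j<N$, and one legal boundary marking, of twist $r-2-2j$. Its moduli space is a point.

Following \cite{TZ1,TZ2}, consider collections of connected open graded surfaces with legal markings, joined by \emph{dashed lines}. A dashed line pairs an internal marking of twist $j<N$ with a boundary marking of twist $r-2-2j$. The internal marking of an elementary disk may not be paired. The resulting graph must be connected, and the genus of the collection is its first Betti number plus the sum of the genera. Let $\mathcal P$ be the moduli space of collections of genus $g$ whose unpaired markings are labelled and have twists $a_1,\dots,a_l$ and $b_1,\dots,b_k$. It is compact of dimension $3g-3+k+2l$. We give it the relative orientation $(-1)^{\#\{\text{dashed lines}\}}\prod o_v$.

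\begin{dfn}
With exponent $0$ at the paired internal markings, set
\[
\langle\tau^{a_1}_{d_1}\cdots\tau^{a_l}_{d_l}\sigma^{b_1}\cdots\sigma^{b_k}\rangle^o_g=\int_{\mathcal P}\Omega .
\]
\end{dfn}

This is the integral of a cohomology class over a closed space, because the faces of $\mathcal P$ cancel in pairs. Call a boundary node face \emph{inserted} if its legal side is an elementary disk with paired internal marking. Given any other boundary node face, normalize the node. Replace the illegal half-node, of twist $2j$, by an internal marking of twist $j$, and pair it with the legal half-node. The new component of $\mathcal P$ has an inserted face, where the new marking reaches the boundary. This is a bijection between the two kinds of faces. Corresponding faces carry the same form by (C1), and opposite orientations by Proposition \ref{prop:or}(a),(c). Finally, the two gradings of a contracted boundary cancel by (C3) and Proposition \ref{prop:or}(d).

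\section{The hole-closing theorem}\label{sec:close}
Fix $p\ge0$, $h\ge1$, and $l$ internal markings with twists $a_i$ and exponents $d_i$. Let $c_1,\dots,c_h$ be variables.

\begin{dfn}
A \emph{diagram} is a collection of connected open graded surfaces, called \emph{vertices}, which carry these $l$ internal markings and have only legal boundary markings. Some markings of twist $0$ are declared \emph{background points}. The other boundary markings are paired into \emph{edges}, with twists adding up to $r-2$. We impose two conditions.
\begin{enumerate}
\item Attaching a band for each edge gives a connected oriented surface with $p$ handles and $h$ boundary circles. These circles, the \emph{holes}, are labelled $1,\dots,h$.
\item No vertex is \emph{forbidden}, that is, a disk with exactly three markings, all on the boundary, at least one of which is a background point.
\end{enumerate}
The \emph{weight} $w$ is the product of $c_i$ for each background point on hole $i$, and of $-1/(c_i+c_j)$ for each edge whose band has its sides on holes $i$ and $j$.
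\end{dfn}

Let $\mathcal G$ be the moduli orbifold of diagrams. It has finitely many components of each dimension. To see this, let $n_v$ count the edge ends at $v$. The numbers $2g_v-2+2l_v+n_v$ have a fixed sum. If there are several vertices, each of these numbers is at least $-1$, and it is positive when $\dim\Mbar_v=0$.

Assume $2p-2+h+l>0$. Let $X_{p,h,l}$ be the moduli space of stable surfaces with $p$ handles, $h$ labelled and possibly contracted boundary circles, and $l$ internal markings. Define $q:\mathcal G\to X_{p,h,l}$ by turning edges into boundary nodes, forgetting the spin structure and the background points, and stabilizing. For a form $\alpha$ of even degree on $X_{p,h,l}$ put
\[
\cZ_{p,h,l}(\alpha)=\int_{\mathcal G}w\,\Omega\wedge q^*\alpha .
\]
For $h=0$ we take $X_{p,0,l}=\Mbar_{p,l}$, and let $\mathcal G$ be the closed $r$-spin moduli space, with $w=1$. The number $\cZ_{p,h,l}(1)$ makes sense without the stability assumption.

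\begin{thm}\label{thm:close}
If $2p-2+h+l>0$, then
\begin{equation}\label{eq:close}
\cZ_{p,h,l}(1)=r^h\int_{\Mbar^{1/r}_{p,(a_1,\dots,a_l,N-1,\dots,N-1)}}c_W^m\prod_{i=1}^l\psi_i^{d_i}\prod_{j=1}^h\Big(\sum_{d\ge0}f_d(c_j)\psi_{l+j}^d\Big).
\end{equation}
Moreover, $\cZ_{0,1,1}(1)=\delta_{a_1,N-1}\,2^{d_1}c_1^{2d_1+1}/(2d_1+1)!!$.
\end{thm}

\begin{rmk}
Let $m=1$ and $l=0$. A vertex contributes only if $e=\dim\Mbar_v$, which reads $\sum(r-b_j)=2(r+1)(1-g_v)$. So only finitely many types contribute, and all are disks. Thus \eqref{eq:close} is a ribbon graph formula. For $r=2$ the graphs are trivalent, and it is Kontsevich's main identity.
\end{rmk}

\subsection{The angular form of a hole}
Write $X=X_{p,h,l}$. Let $\pi:Y\to X$ be the moduli space with one extra boundary point $x$ on hole $h$. Let $D\subset Y$ be the locus where that hole bounds a disk whose only special points are $x$ and an internal node. It has codimension two, and $D\cong X_{p,h-1,l+1}$. The map $\pi$ identifies $D$ with the face of $X$ where hole $h$ is contracted.

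Away from this face, $\pi$ is a topological circle bundle, oriented by $\partial\Sigma$. So it is the unit bundle of a Hermitian line bundle $\mathbb K$. The normal bundle of $D$ is $\LL_{l+1}^\vee$, and the nearby fibres of $\pi$ wind once around $D$, clockwise. Hence $\mathbb K$ extends over $X$, with $\mathbb K|_D\cong\LL_{l+1}$. After smoothing, we obtain a section of $\pi^*\mathbb K$ that vanishes transversally, exactly along $D$, and has degree one on the other fibres.

Choose a connection on $\mathbb K$, with Chern form $\kappa$. Pull back its angular form by this section to get a $1$-form $\vartheta$ on $Y\setminus D$. Then
\[
d\vartheta=-\pi^*\kappa,\qquad [\kappa]|_D=\psi_{l+1}.
\]
The integral of $\vartheta$ is $1$ on each fibre of $\pi$, and tends to $1$ on small clockwise circles around $D$.

\begin{prop}\label{prop:stokes}
$\cZ_{p,h,l}$ vanishes on exact forms. For a closed form $\alpha$,
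\begin{equation}\label{eq:stokes}
2c_h\,\cZ_{p,h,l}(\alpha)+\frac{\partial}{\partial c_h}\cZ_{p,h,l}(\kappa\wedge\alpha)=-r\,\cZ_{p,h-1,l+1}(\alpha|_D),
\end{equation}
where the new internal marking has twist $N-1$ and exponent $0$.
\end{prop}

\begin{proof}
A \emph{pointed diagram} is defined like a diagram, but has one more legal marking $x$ of twist $0$ on hole $h$. This marking has weight $1$ and is not a background point. Let $\mathcal G'$ be the moduli space of pointed diagrams, with its map $q:\mathcal G'\to Y$. We apply Stokes' theorem to $w\,\Omega\wedge q^*(\vartheta\wedge\pi^*\alpha)$, after removing a small neighbourhood of $q^{-1}(D)$.

\medskip\noindent\emph{Part 1: the interior.} We claim that
\begin{equation}\label{eq:der}
\int_{\mathcal G'}w\,\Omega\wedge q^*\pi^*\gamma=\frac{\partial}{\partial c_h}\cZ_{p,h,l}(\gamma)
\end{equation}
for any form $\gamma$. Differentiating a factor $c_h$ turns a background point into $x$. This gives every pointed diagram in which the vertex of $x$ is not a disk with just three markings. Differentiating $-1/(c_h+c_j)$ squares it, once for each side of the band on hole $h$. This subdivides the edge by a three-pointed disk carrying $x$, and gives the remaining pointed diagrams. That disk counts with sign $+1$ by Proposition \ref{prop:or}(c), and $\pi\circ q$ contracts it. So \eqref{eq:der} holds, and the interior term is $-\partial_{c_h}\cZ_{p,h,l}(\kappa\wedge\alpha)$.

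\medskip\noindent\emph{Part 2: the faces.} Contracted boundaries cancel in pairs, by (C3) and Proposition \ref{prop:or}(d).

On a boundary node face we normalize the node, using (C1) and Proposition \ref{prop:or}(a). Let $y$ be the illegal half-node, and let $u$ be the vertex containing the legal one. The vertex containing $y$ is never forbidden, since it would have two legal markings, contrary to Observation \ref{obs}(a). Conversely, every such configuration in which only $u$ may be forbidden occurs exactly once as a face. Indeed, the vertex obtained by smoothing has positive dimension, so it is not forbidden. There are four cases.
\begin{enumerate}
\item[(i)] $u$ is not forbidden.
\item[(ii)] $u$ carries the half-node, a background point and an edge end.
\item[(iii)] $u$ carries the half-node and two background points.
\item[(iv)] $u$ carries the half-node, a background point and $x$.
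\end{enumerate}

In case (ii), delete $u$ and its edge, and let the other end of that edge be the legal half-node. This gives a face of type (i) with the same form, orientation and map to $Y$. Each face of type (i) arises in two ways, because the background point may lie on either side. If the two sides are on holes $i$ and $j$, the total extra weight is $(c_i+c_j)\cdot\frac{-1}{c_i+c_j}=-1$. So (i) and (ii) cancel.

In cases (iii) and (iv), $y$ has twist $0$, and its vertex remains stable when $y$ is forgotten. For disks this follows from Observation \ref{obs}(a). An annulus marked only by $y$ would force $(p,h,l)=(0,2,0)$. By (C2), $\Omega$ is therefore pulled back under forgetting $y$. In case (iii), $q$ does not depend on $y$ either, so the integral vanishes.

In case (iv), $q$ places $x$ at the position of $y$, and the two cyclic orders on $u$ have total weight $2c_h$. Delete $u$ and forget $y$. Suppose that this creates a forbidden vertex. Then the vertex of $y$ has one modulus, and neither $\Omega$ nor $q$ depends on it, so the integral vanishes. Otherwise we obtain an arbitrary diagram, and $y$ runs once around its hole $h$. This circle is oriented as $\partial\Sigma$ by Proposition \ref{prop:or}(e), and maps with degree one to a fibre of $\pi$. Integrating $\vartheta$ over it, we find that case (iv) contributes $2c_h\cZ_{p,h,l}(\alpha)$.

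On $\mathcal G$ only cases (i)--(iii) occur. This proves that $\cZ_{p,h,l}$ vanishes on exact forms.

\medskip\noindent\emph{Part 3: the residue.} On $q^{-1}(D)$, an internal node of some vertex cuts off a tree of disks. This tree contains all of hole $h$ and no internal marking. Its unpaired markings have twist $0$, so the node has twist $N-1$ or is not NS.

Suppose first that it is NS. Then every disk of the tree has $e=0$. By (C1), the form $\Omega\wedge q^*\pi^*\alpha$ does not depend on the moduli of the tree, so only rigid trees contribute. A rigid leaf not containing the node would have two unpaired markings. One of them would be a background point, which is forbidden. So the tree is a single elementary disk, with boundary marking $x$.

Suppose next that the node is not NS. Each subtree hanging from the disk at the node has $e=0$, and is attached to it at a marking of twist $0$. Consider a tree together with a point of its moduli space. Reversing the grading along the circle at the node does not change $q$, but the data need not be invariant, so we argue with closed cycles. Forgetting the boundary markings of this circle maps the stratum to a contracted boundary face. We may strengthen (C3) in Lemma \ref{lem:coh}, by requiring the data on every such stratum to be pulled back from that face. Here ``such a stratum'' means one where a non-NS internal node cuts off a disk whose other special points are boundary markings of twist $0$. The requirement is possible because contracting this disk does not change $H^*(S)$ or any $\LL_i$. It agrees with (C2). It also agrees with (C1), since a disk bubbling off this circle has $e=0$ and leaves a half-node of twist $0$, provided we give empty data to all disks with $e=0$ and no internal marking. So in the induction we extend over these strata immediately after the corresponding contracted boundary strata. For data chosen in this way, only rigid trees contribute, as before. The disk at the node would then have the single legal marking $x$. But $S$ has degree $0$ on it, so its number of legal markings is even. Hence there is no contribution.

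\emph{We include this strengthened form of} (C3) \emph{in the definition of the data, here and in Section} \ref{sec:corr}.

Removing the elementary disk leaves an arbitrary diagram for $(p,h-1,l+1)$, or a closed $r$-spin curve if $h=1$. For each smoothing direction there are $r$ gluings of the spin structures. By Proposition \ref{prop:or}(b),(c), the residue is $r\cZ_{p,h-1,l+1}(\alpha|_D)$.

Stokes' theorem equates the interior term with the sum of the contributions of Parts 2 and 3. This is \eqref{eq:stokes}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:close}}
The right-hand side of \eqref{eq:stokes} does not depend on $c_h$, and $\kappa$ is nilpotent. Also $f_d(c)=(-\frac1{2c}\partial_c)^d(-\frac1{2c})$. Iterating \eqref{eq:stokes} therefore gives
\[
\cZ_{p,h,l}(\alpha)=r\sum_{d\ge0}f_d(c_h)\,\cZ_{p,h-1,l+1}\big(\psi_{l+1}^d\,\alpha|_D\big)
\]
for every even cohomology class $\alpha$. Applying this $h$ times proves \eqref{eq:close}.

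Now let $(p,h,l)=(0,1,1)$. Diagrams exist only for $a_1=N-1$. Write $\cZ_d$ for $\cZ_{0,1,1}(1)$ with $d_1=d$. By a dimension count it is a multiple of $c_1^{2d+1}$, and $\cZ_0=c_1$.

On a pointed diagram, take the unit tangent vector at $z_1$ that points along the hyperbolic geodesic towards $x$, or towards the special point through which $x$ is reached. Let $\vartheta$ be the pullback of the angular form of $\LL_1^\vee$ by this vector. It is smooth, $d\vartheta=\psi_1$, and it has integral $1$ on the circle of case (iv). Parts 1 and 2 apply unchanged, and there is no residue. Hence $\partial_{c_1}\cZ_{d+1}=2c_1\cZ_d$, which gives the stated value. \qed

\section{Computation of the open partition function}\label{sec:fourier}
\subsection{The formal integral}
Let $\Zv(s,t)$ be defined like $Z^o$, with each correlator replaced by the single integral $\int_{\Mbar_v}\Omega$. It may depend on the data. Write $t_0=(t^0_0,\dots,t^{N-1}_0)$. By Proposition \ref{prop:or}(c), the rigid disks contribute $(t_0\cdot s+V(s))/\ep$ to $\log\Zv$, where
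\[
V(s)=\frac13\sum_{i+j+k=r-2}s_is_js_k .
\]
We record two consequences of the dimension constraint.
\begin{itemize}
\item[($*$)] Each coefficient of $\log\Zv$ is a polynomial in the twist $0$ variables $s_{N-1}$ and $t^0_0$. Among the terms involving only $s$ and $t_0$, there is no non-rigid disk with at most two non-zero twists, and no annulus with all twists zero.
\end{itemize}
The first holds because a marking of twist $0$ raises the dimension without changing $e$. The second holds because these types have $e=0$.

Put $s=y+(0,\dots,0,c)$. Then
\[
V(s)-c^2s_0=V_0+Q(y)+V(y),\qquad V_0=-\tfrac23\delta_{r,2}c^3,\qquad Q(y)=c\sum_jy_jy_{N-1-j}.
\]
Give $y$, $\ep$ and $t$ the degrees $1$, $2$ and $3$. Let $R$ be a series of non-negative degree which, for each monomial in $t$, has finitely many terms in each degree. We define
\[
\int_ce^{(V_0+Q)/\ep}R\,ds=c^{-N/2}e^{V_0/\ep}\,(e^{\Delta}R)\big|_{y=0},\qquad
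\Delta=-\frac{\ep}{4c}\sum_j\partial_{y_j}\partial_{y_{N-1-j}} .
\]
This is the usual formal Gaussian integral, with its determinant factor. It permits integration by parts, and is unchanged by an infinitesimal shift of the point of expansion.

\begin{prop}\label{prop:ver}
We have $\int_ce^{-c^2s_0/\ep}\Zv(s,t)\,ds=\Psi(t,c)=\int_c\Zv(s,\hat t)\,ds$.
\end{prop}

\begin{proof}
By ($*$), the first integrand is $e^{(V_0+Q)/\ep}$ times the exponential of a series of positive degree. That series consists of the vertices which are not forbidden, with weight $c$ for each background point. The propagator is $-\ep/2c$. By Wick's theorem, the logarithm of $(e^\Delta R)|_{y=0}$ is
\[
\sum_{p,\ h\ge1,\ l}\frac{\ep^{2p-2+h}}{h!\,l!}\sum_{a_i,d_i}\cZ_{p,h,l}(1)\big|_{c_1=\dots=c_h=c}\ t^{a_1}_{d_1}\cdots t^{a_l}_{d_l}.
\]
It has positive degree, so the cases $(p,h,l)=(0,1,0)$ and $(0,2,0)$ do not contribute. Theorem \ref{thm:close} now gives the first equality.

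For the second, let $\lambda=c^2$ and $L=\partial_{t^0_0}-\sum t^a_{d+1}\partial_{t^a_d}$. The closed string equation reads
\[
L\log Z^c=\frac1{2r\ep^2}\sum_at^a_0t^{r-2-a}_0 .
\]
Since $\partial_\lambda f_d=-f_{d+1}$, applying $L+\partial_\lambda$ to the logarithms of the three factors of $\Psi$ gives
\[
-\frac r{8\lambda},\qquad \frac{t_0^{N-1}}{2c\ep},\qquad -\frac{t_0^{N-1}}{2c\ep}+\frac r{8\lambda}.
\]
Thus $(L+\partial_\lambda)\Psi=0$. The flow of $L$ is $t(u)^a_d=\sum_k\frac{(-u)^k}{k!}t^a_{d+k}+\delta_{a,0}\delta_{d,0}u$. By ($*$), the integral
\[
\int_ce^{-(c^2+u)s_0/\ep}\,\Zv(s,t(u))\,ds
\]
is defined, and its coefficients are polynomials in $u$. By the first equality and shift invariance, its Taylor series in $u$ is $\Psi(t(u),\sqrt{c^2+u})=\Psi(t,c)$. So it is constant in $u$. Setting $u=-c^2$ completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm:exist} and \ref{thm:main}}
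Expand $\Zv=e^{t_0\cdot s/\ep}\sum_\nu t_0^\nu Z_\nu$, where $\nu$ is a multi-index and $Z_\nu$ does not involve $t_0$. The exponential accounts for the elementary disks.

Consider an internal marking of twist $j<N$ and exponent $0$ on a non-elementary component. In the sum defining $Z^o$ there are three possibilities for it. It may be unpaired, with factor $t^j_0$. It may be paired with an elementary disk, with factor $-t_0^j$. Or it may be paired with a boundary marking of a non-elementary component, which amounts to applying $-\ep\partial_{s_j}$. The first two cancel, as in \cite{TZ2}, so
\begin{equation}\label{eq:pi}
Z^o=e^{t_0\cdot s/\ep}\sum_\nu(-\ep\partial_s)^\nu Z_\nu .
\end{equation}

This sum converges in our grading. Indeed, by ($*$) the logarithm of $e^{-V/\ep}\sum t_0^\nu Z_\nu$ still has positive degree if $t^0_0$ is given degree $0$ and the other entries of $t_0$ degree $1$. Its coefficients are polynomials in $t_0^0$. The operator $\ep\partial_{s_j}+\partial_{s_j}V$ does not lower the degree, and raises it when $j>0$.

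We may therefore replace $t$ by $\hat t$ in \eqref{eq:pi} and integrate by parts term by term. This gives $\int_cZ^o(s,\hat t)\,ds=\int_c\Zv(s,\hat t)\,ds$, and \eqref{eq:main} follows from Proposition \ref{prop:ver}.

It remains to invert the transform. By \eqref{eq:pi},
\[
Z^o(s,\hat t)=e^{(V_0+Q+\zeta\cdot s)/\ep}R,\qquad \zeta=\hat t_0+(c^2,0,\dots,0),
\]
where $R$ depends only on $y$ and the other entries of $\hat t$. Together with $\zeta$, these entries are a triangular linear change of the variables $t$. Completing the square gives
\[
e^\Delta\big(e^{\zeta\cdot y/\ep}R\big)\big|_{y=0}=\exp\Big(-\frac1{4c\ep}\sum_j\zeta_j\zeta_{N-1-j}\Big)\,(e^\Delta R)\big|_{y_j=-\zeta_{N-1-j}/2c}.
\]
Since $e^\Delta$ is invertible, $\Psi$ determines $R$, and hence $Z^o$, by operations defined over $\mathbb Q$. As $\Psi$ involves no choices, Theorem \ref{thm:exist} follows as well. \qed

\subsection{Proof of Corollary \ref{cor:wr}}
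We use the theorem of \cite{FSZ} in the normalization of \cite{BCT3}, with genus parameter $\sqrt r\,\ep$, and apply the scaling symmetry $T_n\mapsto\gamma^nT_n$. It says that $Z^c$ is a KP tau function, independent of $T_{r},T_{2r},\dots$, in the times
\[
T_n=\frac{\sqrt{-1}\,(-r)^d}{\ep\prod_{i=0}^d(a+1+ri)}\,t^a_d,\qquad n=rd+a+1 .
\]
We set $T_r=T_{2r}=\dots=0$. The wave function is $\Phi(z)=e^{\sum T_nz^n}Z^c(T_n-\frac1{nz^n})/Z^c(T)$. Every KP tau function satisfies \cite{AvM}
\[
\det\big(\partial_{T_1}^{i-1}\Phi(z_j)\big)_{i,j=1}^N=\prod_{i<j}(z_j-z_i)\;e^{\sum_{j,n}T_nz_j^n}\;\frac{Z^c\big(T_n-\sum_j\frac1{nz_j^n}\big)}{Z^c(T)} .
\]
For the roots of $z^N=-\sqrt{-1}\,c$, only $n=N(2d+1)$ contributes to the power sums, and this corresponds to $a=N-1$. For such $n$ we have $T_n=\frac{\sqrt{-1}\,(-2)^d}{\ep N(2d+1)!!}t^{N-1}_d$. The shift of $T_n$ is then the shift of $t_d^{N-1}$ by $r\ep f_d(c)$, and the exponent is $(\xi-V_0)/\ep$. \qed

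\section{Comparison with the disk theory, and an example}\label{sec:compare}
\subsection{Positivity at contracted boundaries}
Let $F^{\mathrm{ext}}(t)$ be the generating series of the genus-zero closed extended correlators $\langle\tau_0^{-1}\tau^{a_1}_{d_1}\cdots\tau^{a_l}_{d_l}\rangle^{\mathrm{ext}}_0$, normalized as in \cite{TZ2}.

\begin{prop}\label{prop:compare}
Impose the positivity condition of \cite{TZ2} at the contracted boundary of every disk component without boundary markings. The genus-zero correlators then become the relative Euler numbers of \cite{TZ2} for $\h=N-1$, taken with our orientation. If $m\ge3$, no correlator changes. If $m=1$, the right-hand side of \eqref{eq:main} is multiplied by $\exp(\pm F^{\mathrm{ext}}(\hat t)/2\ep)$, for a fixed sign.
\end{prop}

\begin{proof}
In genus zero the Witten forms are compatible Euler forms. For even $r$ and $\h=N-1$, point insertion leaves only contracted boundaries. We impose positivity by translating $\phi$ by a section that is supported near such a face and has large positive value at the contracted point. On a disk this face meets no boundary node face. So only the vertex integrals of disks without boundary markings change. These disks have odd $e$, and their integrals were zero.

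For $m\ge3$ they remain zero, since a form of odd degree has square zero. Let $m=1$. The face is an $r$-fold cover of the closed $r$-spin moduli space. Evaluation at the contracted point splits $\mathcal W$ as $\mathcal W'\oplus\R$, where $\mathcal W'$ is the closed Witten bundle with twist $-1$ at that point. Translating along $\R$ changes the integral by
\[
\pm\int_0^\infty\rho(b)\,db\ \cdot\ r\int e(\mathcal W')\prod\psi_i^{d_i}=\pm\tfrac12\langle\tau_0^{-1}\tau^{a_1}_{d_1}\cdots\tau^{a_l}_{d_l}\rangle^{\mathrm{ext}}_0 .
\]
The sign is determined by the pinched disk in Proposition \ref{prop:or}, so it is always the same. Hence $\Zv$ is multiplied by $\exp(\pm F^{\mathrm{ext}}/2\ep)$. This factor does not depend on $s$ and respects ($*$), so the passage from $\Zv$ to $Z^o$ is unchanged.
\end{proof}

\subsection{A check for $r=4$}
The following computation is not used above, but it tests the signs and constants. Let $r=4$, $m=1$ and $t=0$. Then $\log\Zv=(s_0s_1^2+\beta s_0^5)/\ep$, where $\beta$ comes from $24$ pentagons. Along the boundary of a pentagon, the rank two bundle $\mathcal W$ splits into two lines. These lines make a positive quarter turn around the boundary, so $\beta=24\cdot\frac14/5!=\frac1{20}$. The first integral in Proposition \ref{prop:ver} is therefore
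\[
\exp(-\beta\ep^4\partial_\lambda^5)\,\lambda^{-1/2}=c^{-1}\Big(1+\frac{189}{128}\frac{\ep^4}{c^{10}}+\cdots\Big).
\]
In $\Psi$, this coefficient comes from $(p,h)=(0,6),(1,4),(2,2)$. The known $4$-spin numbers (see \cite{LVX}) give $\frac7{40}+\frac{13}{16}+\frac{313}{640}=\frac{189}{128}$.

\subsection{Limits of the method}
Our argument needs legal markings of twist $0$, and these occur only when $r$ is even and $\h$ is maximal. We have not treated odd $r$, and in particular the quintic, or the levels $\h<N-1$. We have also excluded internal markings of twist $r-1$. Corollary \ref{cor:wr} suggests that the level $\h$ theory is governed by a Wronskian of $\h+1$ wave functions, but we do not prove this.

\end{document}
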